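\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title{on uniform and coarse embeddings into Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\big\lVert#1\big\rVert}
\newcommand{\triple}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\maps}[1]{\overset{#1}\longrightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\saa}{\Rightarrow}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\begin{document}

\maketitle

\begin{abstract}
If a Banach space $X$ of type $p\in[1,2]$ embeds coarsely or uniformly into a $q$-concave Banach lattice (for example, into $L^q$), then, for all $0<r<p$ and $s>q$, random vectors $U$ and $Z$ in $X$ satisfy
$$
\norm{\xi(Z)}_s\leqslant\norm{\xi(U)}_r\ \text{ for all }\xi\in X^*\quad\saa\quad\norm Z_s\leqslant C\norm U_r.
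$$
Thus Pisier's inequality for subspaces of lattices survives nonlinear embeddings. It follows that $X$ has the Gordon--Lewis property if it has nontrivial type and cotype $2$, and that, for $1<p<2$, some quotient of $\ell^p$ embeds neither coarsely nor uniformly into any lattice of finite cotype.
\end{abstract}

\

We show here that the order structure of a Banach lattice leaves a linear trace on every Banach space that maps into it in a nondegenerate way, however nonlinear the map may be. The problem in the background is the following.
\begin{quest}\label{quest}
Which Banach spaces embed coarsely or uniformly into $L^q$, $1\leqslant q<\infty$, or, more generally, into a Banach lattice of finite cotype?
\end{quest}
All spaces are real and nonzero. For a map $X\maps\phi E$, set
$$
\omega_\phi(t)=\sup_{\norm{x-y}\leqslant t}\Norm{\phi(x)-\phi(y)}.
$$
The map is a {\em coarse embedding} if $\omega_\phi$ is finite and $\inf_{\norm{x-y}\geqslant t}\norm{\phi(x)-\phi(y)}$ tends to infinity with $t$. It is {\em almost uncollapsed} if $\inf_{\norm{x-y}=t}\norm{\phi(x)-\phi(y)}>0$ for some $t>0$. We call $\phi$ {\em admissible} if it is either a coarse embedding or is uniformly continuous and almost uncollapsed. In particular, uniform embeddings are admissible. Subdividing segments shows that admissible maps satisfy $\omega_\phi(t)=O(t)$ as $t\to\infty$. We shall also assume that they are continuous. This is harmless: if $(\chi_i)$ is a locally finite partition of unity subordinate to balls $B(x_i,1)$, then $\sum_i\chi_i\,\phi(x_i)$ is continuous and within distance $\omega_\phi(1)$ of $\phi$.

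For $L^q$ with $q\leqslant2$, Question \ref{quest} was answered by I. Aharoni, B. Maurey and B. S. Mityagin \cite{amm} in the uniform case and by N. L. Randrianarivony \cite{rand} in the coarse case. The spaces in question are the linear subspaces of $L^0$. The proofs rely on positive definite functions, which are not available for $q>2$. There the basic obstruction is the theorem of M. Mendel and A. Naor \cite{mendel} that the cotype index of $X$ is at most that of the target, provided the target has nontrivial type. It was extended to weaker notions of embedding by B. Braga \cite{braga} and C. Rosendal \cite{ratios}. Metric versions of some other specific inequalities of $L^q$ are due to Naor and G. Schechtman \cite{xp,pyth,birs} and to A. Eskenazis and M. Gordin \cite{eg}, with applications chiefly to bi-Lipschitz and snowflake embeddings. Finally, Rosendal \cite{ros} showed that, for almost transitive $X$ with amenable isometry group, a uniformly continuous almost uncollapsed map into $E$ can be improved to a simultaneously uniform and coarse embedding into a space with the local properties of $L^2(E)$. One would then like to know which of these local properties, apart from cotype, are inherited by $X$ itself.

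Our main result transfers a whole family of linear inequalities at once and needs no symmetry of $X$. Unless stated otherwise, random vectors take finitely many values, and $\norm U_r=(\E\norm U^r)^{1/r}$. For $0<r,s<\infty$, say that $X$ satisfies the {\em $(r,s)$-comparison principle} if there is a constant $C$ such that, whenever random vectors $U$ and $Z$ in $X$ satisfy
\begin{equation}\label{weak}
\norm{\xi(Z)}_s\leqslant\norm{\xi(U)}_r\qquad\text{for all }\xi\in X^*,
\end{equation}
we have $\norm Z_s\leqslant C\norm U_r$. Recall that a Banach lattice has finite cotype exactly when it is $q$-concave for some $q<\infty$. In such a lattice, (\ref{weak}) gives $(\E|Z|^s)^{1/s}\leqslant(\E|U|^r)^{1/r}$, so the principle holds for $r\leqslant1$ and $s\geqslant q$. For $r=1$, this is G. Pisier's inequality $\pi_s(T)\leqslant C\pi_1(T^*)$ for finite rank operators into the space \cite{pisier78}. It is a standard tool for showing that a space does not embed linearly into a lattice of finite cotype (see also \cite{gl,cn}).

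\begin{thm}\label{main}
Suppose $X$ is a Banach space of type $p\in[1,2]$ with an admissible map into a $q$-concave Banach lattice, $1\leqslant q<\infty$. Then $X$ satisfies the $(r,s)$-comparison principle for all $0<r<p$ and $q<s<\infty$.
\end{thm}

Every space has type $1$, so the theorem applies to all $X$. For $q>2$, the range of $s$ is optimal up to the endpoint, because the principle implies cotype $\max\{s,2\}$.

We derive Theorem \ref{main} from a statement about a larger class of targets. For $0<\eta\leqslant1$, call $E$ {\em $\eta$-curved} if there is a constant $\kappa$ such that
$$
\norm{T\otimes{\sf id}_E}_{L^2(E)\to L^2(E)}\leqslant\kappa\norm T^\eta
$$
for every operator $T$ between $L^2$-spaces of regular norm at most $1$. The latter means that $\norm{T\otimes{\sf id}_Y}\leqslant1$ for every Banach space $Y$. This notion goes back to V. Lafforgue \cite{lafforgue} and Pisier \cite{pisier10}. It passes to subspaces and quotients, to $L^2(E)$, and to spaces finitely representable in $E$. By interpolation, $E$ is $\eta$-curved whenever its complexification is a complex interpolation space $[E_0,H]_\eta$ with $H$ a Hilbert space. Thus commutative and noncommutative $L^q$-spaces, $1<q<\infty$, are examples.

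\begin{thm}\label{curved}
Suppose $X$ has type $p\in[1,2]$ and $X\maps\phi E$ is an admissible map into an $\eta$-curved space. Assume that $\omega_\phi(t)=o(t)$ and $\omega_\phi(t)=O(t^\theta)$ as $t\to\infty$, where $0\leqslant\theta\leqslant1$. Then $X$ satisfies the $(r,s)$-comparison principle for all $0<r<p$ and $2\theta/\eta<s<\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{curved}]
Let $X\maps\phi E$ be admissible with $E$ a $q$-concave lattice. Increasing $q$ slightly, we may assume that $q>1$. If the principle fails in $X$, it fails in a separable subspace, so we may also assume that $X$ and $E$ are separable. By Theorem 1.b.14 and Proposition 1.d.8 of \cite{lt}, we can then take $E$ to be a K\"othe function space on a probability space $\Omega$ with $q$-concavity constant $1$.

Let $L$ be the space of measurable functions $u$ on $\Omega\times\R$ for which
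$$
\norm u_L=\Big\lVert\int_\R|u(\,\cdot\,,t)|^2\,dt\Big\rVert_E^{1/2}<\infty.
$$
This is the $2$-convexification of the $q$-concave lattice $E(L^1)$, so it is $2$-convex and $2q$-concave with constants $1$. Pisier proved that a K\"othe function space that is $v'$-convex and $v$-concave with constants $1$, where $2<v<\infty$, has complexification of the form $[E_0,L^2]_{2/v}$ (Theorem 2.3 \cite{pisier79}). Hence $L$ is $\frac1q$-curved.

Define $E\maps\Phi L$ by $\Phi(e)(w,t)=1_{\{t\leqslant e(w)\}}-1_{\{t\leqslant0\}}$. Then
$$
\Norm{\Phi(e)-\Phi(e')}_L=\norm{e-e'}_E^{1/2}.
$$
So $\Phi\circ\phi$ is admissible and $\omega_{\Phi\circ\phi}(t)=O(t^{1/2})$. Theorem \ref{curved} applies with $\theta=\frac12$ and $\eta=\frac1q$, and $2\theta/\eta=q$.
\end{proof}

The proof of Theorem \ref{curved} starts, as in \cite{mendel}, by smoothing $\phi$. We smooth with a random series of LePage type built from $U$, which suppresses the frequencies $\xi$ for which $\norm{\xi(U)}_r$ is large. By (\ref{weak}), the remaining frequencies are small on most values of $Z$. Differences of high order in the direction $Z$ turn this into a Hilbert space estimate with arbitrarily good polynomial decay. That decay survives the passage to $E$ and outweighs the growth of $\phi$.

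We set this up without the assumption $\omega_\phi(t)=o(t)$, since the construction will be used twice. So let $X$ have type $p$ with constant $\tau$, let $E$ be $\eta$-curved with constant $\kappa$, and let $X\maps\phi E$ be admissible with $\omega_\phi(t)=O(t^\theta)$. Fix $0<r<p$, $s>2\theta/\eta$ and an integer $n\geqslant\max\{2,s/2\}$, and put
$$
A=\tau\Big(\sum_{k\geqslant1}k^{-p/r}\Big)^{1/p}.
$$
After rescaling $\phi$, we may assume that there are $D,R>0$ with
\begin{equation}\label{upper}
\omega_\phi(t)\leqslant\min\big\{1+t,\;D(1+t)^\theta\big\}\qquad\text{for all }t\geqslant0,
\end{equation}
\begin{equation}\label{lower}
\norm{x-y}=R\;\;\saa\;\;\Norm{\phi(x)-\phi(y)}\geqslant2A+8.
\end{equation}
Indeed, replace $\phi$ by $x\mapsto\phi(ax)/\omega_\phi(a)$, taking $a=1$ for a coarse embedding and $a$ sufficiently small for a uniformly continuous almost uncollapsed map. This does not affect whether $\omega_\phi(t)=o(t)$. The constants $B,C_1,C_2,\ldots$ below depend only on the data fixed so far.

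Now let $F\subseteq X$ be finite-dimensional and let $\mu$ be a finitely supported probability measure on its unit sphere. Take independent random variables $x_1,\gamma_1,x_2,\gamma_2,\ldots$, where $x_k$ has law $\mu$ and $\gamma_k$ is a standard Gaussian, and set
$$
W=\sum_{k\geqslant1}k^{-1/r}\gamma_kx_k.
$$
By the type inequality, the series converges in $L^p(F)$ and $\E\norm W\leqslant A$. For $t\geqslant0$, we have $e^{-t/2}\leqslant1-\frac13\min\{1,t\}$ and $\sum_k\min\{1,k^{-2/r}t^2\}\geqslant t^r-1$. Hence, for $\xi\in F^*$,
\begin{equation}\label{decay}
\widehat W(\xi):=\E e^{i\xi(W)}=\prod_{k\geqslant1}\int e^{-k^{-2/r}\xi(x)^2/2}\,d\mu(x)\leqslant\exp\Big(\frac{1-\norm\xi_{L^r(\mu)}^r}3\Big).
\end{equation}

For a finite signed measure $\nu$ on $F$, we write $\nu*h(y)=\int h(y+x)\,d\nu(x)$ and $\hat\nu(\xi)=\int e^{i\xi(x)}\,d\nu(x)$, and $\norm\nu$ is the total variation. If $\nu$ is instead a measure on $\R$ and $x\in F$, then $\nu_x$ denotes its image under $t\mapsto tx$. For $k\geqslant0$, let $P_kh(y)=\E\,h(y+2^kW)$.

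Let $F\maps fE$ be the convolution of $\phi|_F$ with a smooth probability density supported in the unit ball ${\sf B}_F$, and put
$$
g=P_0f.
$$
Both $f$ and $g$ are smooth with bounded derivatives of every positive order, and $\omega_f,\omega_g\leqslant\omega_\phi$. By (\ref{upper}), $\norm{g-\phi}\leqslant2+(1+A)$ on $F$. So (\ref{lower}) gives
\begin{equation}\label{glower}
\Norm{g(y+Rz)-g(y)}\geqslant2\qquad\text{for all }y,z\in F\text{ with }\norm z=1.
\end{equation}
Also by (\ref{upper}),
\begin{equation}\label{amplitude}
\norm{f-P_kf}_\infty\leqslant\E\,\omega_\phi\big(2^k\norm W\big)\leqslant D(1+A)2^{k\theta}.
\end{equation}

Fix a nonprincipal ultrafilter $\mathcal U$ on the integers $m\geqslant1$. For a bounded continuous map $F\maps hE$, define
$$
[h]=\lim_{m\to\mathcal U}\Big(\frac1{{\sf vol}(m{\sf B}_F)}\int_{m{\sf B}_F}\norm{h(y)}^2\,dy\Big)^{1/2}.
$$
The balls $m{\sf B}_F$ form a F\o lner sequence, so this seminorm is translation invariant and satisfies $[\nu*h]\leqslant\norm\nu[h]$. Given a finitely supported probability measure $\sigma$ on $F$ and maps $h_z$ indexed by its support, put
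$$
\triple{h_z}=\Big(\sum_z\sigma(z)[h_z]^2\Big)^{1/2}.
$$

The curvature of $E$ enters only through the following estimate. Suppose that $\nu^z$ are measures on $F$ with $\norm{\nu^z}\leqslant1$ and $\sum_z\sigma(z)|\widehat{\nu^z}(\xi)|^2\leqslant d^2$ for all $\xi\in F^*$. Then every bounded continuous $h$ satisfies
\begin{equation}\label{multiplier}
\triple{\nu^z*h}\leqslant\kappa d^\eta\norm h_\infty.
\end{equation}
To see this, consider the operator $h\mapsto(\nu^z*h)_z$ from $L^2(F)$ to $L^2(\sigma\times F)$. It has norm at most $d$ by Plancherel's theorem and regular norm at most $1$ by Minkowski's inequality. Its $E$-valued extension therefore has norm at most $\kappa d^\eta$. Apply this extension to $h\cdot1_{(m+l){\sf B}_F}$. On $m{\sf B}_F$, the result differs from $\nu^z*h$ by at most $\norm h_\infty\,|\nu^z|(F\setminus l{\sf B}_F)$. Letting first $m$ and then $l$ tend to infinity gives (\ref{multiplier}).

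\begin{lemma}\label{key}
Suppose that $\eps>0$ and $\norm\xi_{L^s(\sigma)}\leqslant\eps\norm\xi_{L^r(\mu)}$ for all $\xi\in F^*$. Let $\nu$ be a compactly supported signed measure on $\R$ with $\norm\nu\leqslant1$ and $|\hat\nu(t)|\leqslant|t|^n$ for all $t$. Then, for every $a>0$,
$$
\triple{\nu_{az}*g}\leqslant B(a\eps)^{\eta s/2}.
$$
\end{lemma}

\begin{proof}
Since $\nu(\R)=0$, the maps $\nu_{az}*P_kf$ are bounded. Also, $2n\geqslant s$ gives $|\hat\nu(t)|^2\leqslant\min\{1,|t|^{2n}\}\leqslant|t|^s$. By the hypothesis on $\sigma$ and by (\ref{decay}),
\[\begin{split}
\sum_z\sigma(z)\big|\hat\nu\big(a\xi(z)\big)\big|^2\,\widehat W(2^k\xi)^2
&\leqslant(a\eps)^s\norm\xi_{L^r(\mu)}^s\exp\Big(\frac{2-2\norm{2^k\xi}_{L^r(\mu)}^r}3\Big)\\
&\leqslant C_1(a\eps2^{-k})^s.
\end{split}\]
So (\ref{multiplier}) yields
\begin{equation}\label{scale}
\triple{\nu_{az}*P_kh}\leqslant C_2(a\eps2^{-k})^{\eta s/2}\norm h_\infty
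\end{equation}
for every bounded continuous $h$. The map $f$ need not be bounded. However, the operators $P_k$ commute, so
$$
g=P_mf+\sum_{k=0}^{m-1}\Big(P_k(f-P_{k+1}f)-P_{k+1}(f-P_kf)\Big).
$$
Combining (\ref{amplitude}) with (\ref{scale}), we get
$$
\triple{\nu_{az}*g}\leqslant\triple{\nu_{az}*P_mf}+C_3(a\eps)^{\eta s/2}\sum_{k\geqslant0}2^{k(\theta-\eta s/2)}.
$$
The series converges because $s>2\theta/\eta$.

It remains to check that $[\nu_{az}*P_mf]\to0$ as $m\to\infty$, for each fixed $z$ in the support of $\sigma$. Here the constants may depend on all the data. The function $u(t)=\nu(]-\infty,t])$ is bounded and compactly supported. Viewing it as a measure on $\R$ and integrating by parts, we have
$$
\nu_{az}*P_mf=-a\,u_{az}*P_m\partial_zf,
$$
where the directional derivative $\partial_zf$ is bounded. Since $n\geqslant2$, we have $|\hat u(t)|=|\hat\nu(t)|/|t|\leqslant|t|$. Moreover, $|\xi(z)|\leqslant\sigma(z)^{-1/s}\eps\norm\xi_{L^r(\mu)}$. Thus (\ref{decay}) shows that
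$$
\sup_{\xi\in F^*}\big|\hat u\big(a\xi(z)\big)\big|\,\widehat W(2^m\xi)=O(2^{-m}).
$$
The claim now follows from (\ref{multiplier}), applied to a single measure.
\end{proof}

We apply the lemma to the following measure. Let $S$ be the uniform probability measure on $[-\frac12,\frac12]$ and put
$$
\nu=2^{-n}(\delta_0-S)^{*n}.
$$
As $|1-\hat S(t)|\leqslant t^2/24$, this $\nu$ satisfies the hypotheses of Lemma \ref{key}. Expanding the power, we find a compactly supported measure $\beta$ with $\norm\beta\leqslant2^n$ and
\begin{equation}\label{split}
\delta_0=2^n\nu+\beta*S.
\end{equation}
Note also that, for $a>0$ and $y,z\in F$,
\begin{equation}\label{derivative}
\partial_z(S_{az}*g)(y)=\frac{g(y+\frac a2z)-g(y-\frac a2z)}a.
\end{equation}

\begin{proof}[Proof of Theorem \ref{curved}]
Since $\omega_\phi(t)=o(t)$, we can fix $M>0$ with $2^nR\,\omega_\phi(M)\leqslant M$. Suppose that $U$ and $Z$ satisfy (\ref{weak}). We may assume that $Z\neq0$, whence also $U\neq0$. Let $F$ be spanned by their values. Let $\mu$ be the law of $U/\norm U$ under the probability density $\norm U^r/\norm U_r^r$, and let $\sigma$ be the law of $Z/\norm Z$ under the density $\norm Z^s/\norm Z_s^s$. Then (\ref{weak}) says that
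$$
\norm\xi_{L^s(\sigma)}\leqslant\eps\norm\xi_{L^r(\mu)}\quad\text{for all }\xi\in F^*,\qquad\text{where}\quad\eps=\frac{\norm U_r}{\norm Z_s}.
$$
We must bound $\eps$ from below.

Let $z\in F$ be a unit vector. By (\ref{split}),
$$
g=2^n\,\nu_{Mz}*g+\beta_{Mz}*S_{Mz}*g.
$$
By (\ref{derivative}), the derivative of the last term in the direction $z$ has norm at most $2^n\omega_\phi(M)/M\leqslant1/R$. That term therefore changes by at most $1$ when its argument is translated by $Rz$. Comparing with (\ref{glower}), we get
$$
2^n\Norm{\nu_{Mz}*g(y+Rz)-\nu_{Mz}*g(y)}\geqslant1\qquad\text{for all }y\in F.
$$
Translation invariance of the seminorm gives $[\nu_{Mz}*g]\geqslant2^{-n-1}$. As $\sigma$ is supported on the unit sphere, Lemma \ref{key} now yields
$$
2^{-n-1}\leqslant\triple{\nu_{Mz}*g}\leqslant B(M\eps)^{\eta s/2}.
$$
Since $B$ and $M$ do not depend on $U$ and $Z$, the theorem follows.
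\end{proof}

If $\phi$ is allowed to grow linearly, it may well be a linear embedding, and the comparison principle can fail. In that case the same lemma produces a linear map instead.

\begin{thm}\label{linear}
Suppose $X$ has type $p\in[1,2]$ and has an admissible map into an $\eta$-curved space $E$. Let $0<r<p$ and $2/\eta<s<\infty$. Then there is a constant $C$ with the following property. Whenever $U$ and $Z$ are random vectors in a finite-dimensional subspace $F\subseteq X$ that satisfy (\ref{weak}), there is a linear map $F\maps TL^2([0,1],E)$ with
$$
\norm{Tx}\geqslant\norm x\ \text{ for all }x\in F\qquad\text{and}\qquad\norm{TZ}_2\leqslant C\big(\norm Z_2+\norm U_r\big).
$$
\end{thm}

\begin{proof}
We use the construction above with $\theta=1$. The case $U=0$ is trivial, so assume that $\norm U_r=1$. Define $\mu$ as in the previous proof, but let $\sigma$ be the law of $Z$ itself. Lemma \ref{key} then applies with $\eps=1$. The map $x\mapsto\partial_xg$ is linear, and (\ref{glower}) gives
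\begin{equation}\label{below}
[\partial_xg]\geqslant\tfrac2R\norm x\qquad\text{for all }x\in F.
\end{equation}

To bound $\triple{\partial_zg}$, put $\Gamma=\beta*S$. This is a compactly supported function with integral $1$, whose distributional derivative is a measure of norm at most $2^{n+1}$. Let $\lambda$ be the derivative of $t\mapsto\Gamma(t)-2\Gamma(2t)$. Integration by parts shows that
$$
\Gamma_{az/2}*\partial_zg-\Gamma_{az}*\partial_zg=a^{-1}\lambda_{az}*g.
$$
We have $\norm\lambda\leqslant3\cdot2^{n+1}$ and, by (\ref{split}),
$$
|\hat\lambda(t)|=2^n|t|\,\big|\hat\nu(t)-\hat\nu(t/2)\big|\leqslant2^{n+1}|t|^{n+1}.
$$
So Lemma \ref{key} applies to $\lambda/(3\cdot2^{n+1})$. Furthermore, $\Gamma_{az}*\partial_zg$ converges uniformly to $\partial_zg$ as $a\to0$, and $\norm{\Gamma_z*\partial_zg}_\infty\leqslant2^n(1+\norm z)$ by (\ref{upper}) and (\ref{derivative}). Summing over $a=2^{-j}$, we obtain
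\begin{equation}\label{above}
\triple{\partial_zg}\leqslant2^n\big(1+\norm Z_2\big)+3\cdot2^{n+1}B\sum_{j\geqslant0}2^{j(1-\eta s/2)},
\end{equation}
and the series converges because $s>2/\eta$.

Finally, $F$ is finite-dimensional. So, for a suitable $m$, the norm of $\partial_xg$ in $L^2(m{\sf B}_F,E)$, taken with normalised measure, is within a factor $2$ of $[\partial_xg]$ for all $x\in F$. This space is isometric to $L^2([0,1],E)$. By (\ref{below}) and (\ref{above}), the map $Tx=R\,\partial_xg|_{m{\sf B}_F}$ is as required.
\end{proof}

We turn to consequences. Recall that $X$ has the {\em Gordon--Lewis property} \cite{gl} if every absolutely summing operator $X\to Y$, viewed as an operator into $Y^{**}$, factors through an $L^1$-space.

\begin{cor}\label{gl}
Suppose $X$ has an admissible map into a $q$-concave Banach lattice.
\begin{enumerate}
\item[(a)] If $X$ has nontrivial type and cotype $2$, then $X$ has the Gordon--Lewis property.
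\item[(b)] If $X$ has type $p>q$, then $X$ embeds linearly into an $L^r$-space for every $q<r<p$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) By Theorem \ref{main}, $X$ satisfies the $(1,s)$-comparison principle for some $s>2$, with a constant $C$. Let $F\subseteq X$ be finite-dimensional and let $F^*\maps vY$ be an operator onto a normed space. By Pietsch's theorem and a discretisation, there is a random vector $U$ in ${\sf B}_F$ with $\norm{v\xi}\leqslant2\pi_1(v)\norm{\xi(U)}_1$ for all $\xi$. If $y_1^*,\ldots,y_m^*\in Y^*$ have weak $\ell^s$-norm at most $1$, then
$$
\Big(\sum_j|\xi(v^*y_j^*)|^s\Big)^{1/s}\leqslant2\pi_1(v)\norm{\xi(U)}_1.
$$
The principle therefore gives $\pi_s(v^*)\leqslant2C\pi_1(v)$. For operators into a space of cotype $2$, the norms $\pi_s$ and $\pi_2$ are equivalent (Theorem 11.13 \cite{djt}), and $2$-summing operators factor through $L^\infty$. Hence $v$ factors through $L^1$ with norm at most $C'\pi_1(v)$, where $C'$ does not depend on $F$. The Gordon--Lewis constants of $F$ and $F^*$ agree (Chapter 17 \cite{djt}). So they are bounded over all $F\subseteq X$, and passing to an ultraproduct proves (a).

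(b) Theorem \ref{main} gives the $(r,r)$-comparison principle. By Theorem 7.3 of \cite{lp}, this characterises the spaces isomorphic to subspaces of $L^r$-spaces.
\end{proof}

Let $\zeta_i,\zeta_j'$ be independent random signs. The space $X$ has Pisier's {\em property $(\alpha)$} \cite{pisier78} if there is a constant $C$ such that
$$
\Big\lVert\sum_{i,j}\alpha_{ij}\zeta_i\zeta_j'x_{ij}\Big\rVert_2\leqslant C\Big\lVert\sum_{i,j}\zeta_i\zeta_j'x_{ij}\Big\rVert_2
$$
for all finite arrays $x_{ij}\in X$ and $\alpha_{ij}=\pm1$.

\begin{cor}
Suppose $X$ has an admissible map into a Banach lattice of finite cotype or into an $\eta$-curved space with property $(\alpha)$. Then $X$ has property $(\alpha)$.
\end{cor}

\begin{proof}
Let $Z_\alpha$ and $Z$ be the sums on the left and on the right above. Take $r=\frac12$ and $s\geqslant2$ large. All moments of a scalar Rademacher chaos of order $2$ are equivalent, so there is a constant $c=c(s)$ such that both $Z_\alpha$ and $Z$ satisfy (\ref{weak}) with $U=cZ$. In the lattice case, Theorem \ref{main} gives the result at once. In the other case, take $T$ from Theorem \ref{linear} for the pair $U,Z$, with $F$ spanned by the $x_{ij}$. Since $L^2(E)$ has property $(\alpha)$, we get
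$$
\norm{Z_\alpha}_2\leqslant\norm{TZ_\alpha}_2\leqslant C'\norm{TZ}_2\leqslant C''\norm Z_2,
$$
with constants independent of the arrays.
\end{proof}

The comparison principle detects much more than cotype and property $(\alpha)$. For $1<p<2$, every quotient of $\ell^p$ is uniformly convex and $\eta$-curved for some $\eta$, and has finite cotype and property $(\alpha)$. Moreover, $\ell^p$ itself embeds coarsely and uniformly into Hilbert space. Nevertheless, we have the following.

\begin{cor}
For $1<p<2$, there is a quotient $X$ of $\ell^p$ with no admissible map into any Banach lattice of finite cotype, and in particular none into any $L^q$, $1\leqslant q<\infty$. Furthermore, no snowflake $(X,\norm{x-y}^\theta)$, $0<\theta<1$, has a bi-Lipschitz embedding into an $\eta$-curved space for any $\eta>0$.
\end{cor}

\begin{proof}
Write $|\cdot|_p$ for the $\ell^p$-norm on $\R^{2m}$. By B. S. Kashin's theorem \cite{kashin}, there are a constant $c$ and $m$-dimensional subspaces $H_m\subseteq\R^{2m}$ on which $|\xi|_2\leqslant cm^{-1/2}|\xi|_1$. Let $X_m=(\R^{2m},|\cdot|_p)/H_m^\perp$, with quotient map $Q$, so that $X_m^*=(H_m,|\cdot|_{p'})$. The $\ell^p$-sum $X$ of the $X_m$ is a quotient of $\ell^p$ and has type $p>1$. By Theorems \ref{main} and \ref{curved}, it suffices to show that $X$ fails the $(1,s)$-comparison principle for every $s\geqslant2$.

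Let $U=Qe_i$, where $e_i$ is a uniformly chosen basis vector, and let $Z=m^{-1/2}Q\zeta$, where $\zeta$ is uniform in $\{-1,1\}^{2m}$. Then $\norm U\leqslant1$. For $\xi\in H_m$, Khintchine's inequality gives
$$
\norm{\xi(Z)}_s\leqslant\sqrt s\,m^{-1/2}|\xi|_2\leqslant c\sqrt s\,m^{-1}|\xi|_1=2c\sqrt s\,\norm{\xi(U)}_1.
$$
On the other hand, let $\Pi$ be the orthogonal projection onto $H_m$. Its rows have Euclidean norm at most $1$, so
$$
m=\E\langle\zeta,\Pi\zeta\rangle\leqslant\norm{Q\zeta}_2\big(\E|\Pi\zeta|_{p'}^{p'}\big)^{1/p'}\leqslant\norm{Q\zeta}_2\sqrt{p'}\,(2m)^{1/p'}.
$$
Thus $\norm Z_s\geqslant\norm Z_2$ is at least a constant multiple of $m^{1/2-1/p'}$, which tends to infinity.
\end{proof}

For the spaces studied in \cite{ros}, the conclusion obtained there can now be turned into a linear one.

\begin{cor}
Suppose an amenable topological group has a strongly continuous action on $X$ by linear isometries with a dense orbit on the unit sphere. Assume that $X$ has type $p\in[1,2]$ and has a uniformly continuous almost uncollapsed map into an $\eta$-curved space $E$. Then either $X$ is finitely representable in $L^2(E)$, or $X$ satisfies the $(r,s)$-comparison principle for all $0<r<p$ and $s>2/\eta$.
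\end{cor}

\begin{proof}
The proof of Theorem 2 of \cite{ros} provides a space $V$ finitely representable in $L^2(E)$ and a continuous coarse embedding $X\maps bV$ with $b(0)=0$ and
$$
\Norm{b(x)-b(y)}=\rho\big(\norm{x-y}\big)
$$
for some function $\rho$. The space $V$ is $\eta$-curved. As $\rho$ is continuous and subadditive, the limit $a=\lim_{t\to\infty}\rho(t)/t$ exists. If $a=0$, Theorem \ref{curved} applies with $\theta=1$. If $a>0$, then $x\mapsto\big(b(mx)/(am)\big)_m$ is an isometric embedding of $X$ into an ultrapower of $V$. By the theorem of G. Godefroy and N. J. Kalton \cite{gk}, every separable subspace of $X$ then has a linear isometric embedding into that ultrapower. So $X$ is finitely representable in $L^2(E)$.
\end{proof}

Theorem \ref{main} gives a necessary condition and stops short of a full answer to Question \ref{quest}. We have not proved that a space of nontrivial type that embeds coarsely into a lattice of finite cotype also embeds linearly into such a lattice, and we do not know whether this is true. The theorem does show that no counterexample can be detected by Pisier's inequality.

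\end{document}
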